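# Pseudo-Codewords Are Unavoidable Beyond Logarithmic Minimum Distance

Claude

*Autonomous unpublished manuscript*

**Abstract.** Graph-cover decoding and linear programming decoding replace a code by a convex relaxation, and they lose against maximum-likelihood decoding because of pseudo-codewords. We determine how large a relaxation must be to avoid this loss. If a linear or semidefinite program of size $N$ describes the cone spanned by a binary linear $[n,k,d]$ code, then $kd/n=O(\log(nN))$. The bound holds for every linear code, allows arbitrary auxiliary variables, and is tight up to the constant. Hence codes of positive rate with exact relaxations of polynomial size have distance $O(\log n)$, the order attained by cycle codes. The same limit applies to determinantal zeta functions with nonnegative entries.

## 1. Introduction

Consider a binary linear code used on a memoryless channel. A decoder that works locally on a Tanner graph has to contend with the codewords of all finite covers of that graph. These pseudo-codewords span the fundamental cone [2], which also decides when the linear programming decoder succeeds [3]. One may try to remove the harmful ones by adding redundant checks, state variables, larger local codes or semidefinite constraints. The goal of this paper is to find out what it costs to remove all of them.

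Cycle codes are the natural point of comparison. Koetter, Li, Vontobel and Walker [1] identified their fundamental cone with the Newton polyhedron of an edge zeta function, and treated general parity-check matrices in [4]. For a cycle code, a linear program of quadratic size even describes the cone of the true codewords (Ex. 2.5). However, at a fixed positive rate the distance of a cycle code is at most logarithmic. It is natural to ask whether some other class of codes is equally tractable and has a larger distance.

We show that there is no such class. Every relaxation of an $[n,k,d]$ code without harmful pseudo-codewords has size

$$N\ \ge\ \frac{1}{2n}\exp\Big(\frac{kd}{c\,n}\Big),$$

where $c$ is an absolute constant. No sparsity, expansion or dual distance is assumed, and $d$ may lie anywhere between $\log n$ and $n$.

The closest results in coding theory concern particular representations. Lafourcade and Vardy [5] proved that every trellis has at least $2^{k(d-1)/n}$ states at some depth. A trellis gives an exact flow relaxation, so our bound extends theirs, up to the constant and a polynomial factor, to all linear and semidefinite programs. Kashyap [6] showed that codes whose fundamental polytope is exact, when all dual codewords are used as checks, are not asymptotically good. His theorem allows exponentially many checks but no auxiliary variables.

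In optimization, strong lower bounds are known for specific polytopes, both for linear programs [7, 8] and for semidefinite programs [9]. Exponential semidefinite bounds were recently obtained for perfect matchings [10] and for constraint satisfaction problems [11]. These results use the structure of the problem at hand, whereas we are given only the numbers $n$, $k$ and $d$.

The paper is organized in five further sections. Sec. 2 defines relaxations and their size. Sec. 3 shows that a suitable shortening of any linear code has many words of nearly minimum weight. Sec. 4 gives a criterion for the existence of harmful pseudo-codewords, and Sec. 5 verifies it for codes with many words in a small Hamming ball. Sec. 6 contains the main result. Two running examples accompany the text: Family A consists of direct sums and Family B of cycle codes.

## 2. Binary Codes and Their Relaxations

We regard words as points of $\mathbb R^n$ and identify them with their supports. We write $|x|$ for the weight and $\operatorname{dist}$ for the Hamming distance. Matrices are real, "psd" means symmetric positive semidefinite, and $\|\cdot\|$ is the Frobenius norm.

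**Definition 2.1.** A *relaxation* of a code $C\subseteq\{0,1\}^n$ is a convex set $\mathcal K\subseteq\mathbb R^n$ containing $C$. It has *size* $N\ge1$ if it is an affine image of the set of psd matrices in some affine space of symmetric $N\times N$ matrices.

A linear program with $N$ nonnegative variables and any number of equations is the special case of diagonal matrices. The definition covers fundamental cones, trellis flows, local marginal polytopes of factor graphs with hidden variables, and the levels of the usual linear and semidefinite hierarchies.

**Definition 2.2.** The relaxation $\mathcal K$ is *exact at* $x_0\in C$ if
$$\mathcal K\subseteq x_0+\operatorname{cone}(C-x_0).$$
Points of $\mathcal K$ outside this set are *harmful pseudo-codewords*. For a linear code we call $\operatorname{cone}(C)$ the *codeword cone*, and *exact* means exact at $0$.

**Remark 2.3.** Maximum-likelihood (ML) decoding minimizes $\langle\gamma,x\rangle$ over $C$, where $\gamma$ is the vector of log-likelihood ratios. The relaxed decoder minimizes over $\mathcal K$. Suppose that $\omega$ is harmful. Separating $\omega$ from the cone and perturbing gives a nonempty open set of vectors $\gamma$ for which $x_0$ is the unique ML codeword but $\omega$ costs less than $x_0$. So on the Gaussian channel, with $x_0$ transmitted, the relaxed decoder fails with positive probability while the ML decoder succeeds.

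Size does not increase under affine maps or under intersection with affine subspaces. Adding a fixed word modulo 2 is an affine symmetry of the cube. Therefore, if a linear code has an exact relaxation of size $N$, then for each codeword it has a relaxation of size $N$ that is exact at that codeword.

**Example 2.4 (Family A).** For large even $m$, the Gilbert–Varshamov bound gives an $[m,m/2]$ code of distance at least $m/10$. Repeat each coordinate $a$ times and take the direct sum of $b$ copies. Then $n=abm$, $k=bm/2$ and $d\ge am/10$. The codeword cone is generated by the words supported in one block, so it has size at most
$$b\,2^{m/2}\le n\,2^{10kd/n}.$$

**Example 2.5 (Family B).** Let $C$ be the cycle code of a graph with $n$ edges. Its fundamental cone requires that no edge carry more weight than the other edges at either endpoint together. This need not be exact. For two triangles joined by a bridge, the vector with value 2 on the bridge and 1 elsewhere is harmful [1].

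Seymour [12] proved that the codeword cone consists of the vectors $\omega\ge0$ for which no edge of any cut carries more than the rest of that cut. Equivalently, for each edge $e$ there is a flow of value $\omega_e$ between the ends of $e$ that avoids $e$ and respects the capacities $\omega$. So the codeword cone has size $O(n^2)$. Cubic graphs of logarithmic girth [13] give such codes with rate above $1/3$ and $d=\Omega(\log n)$.

We access a relaxation only through the following standard fact. It combines the factorization theorem of [7, 14] with a rescaling in the manner of [15].

**Lemma 2.6.** *Let $\mathcal K$ have size $N$, let $F\subseteq\mathcal K$ be finite and nonempty, and let $\ell_i$ be affine functions that are nonnegative on $\mathcal K$. Then there are psd matrices $P_i$ and $Q_x$, $x\in F$, with*
$$\ell_i(x)=\operatorname{Tr}(P_iQ_x),\qquad \operatorname{Tr}Q_x\le N+1,\qquad \operatorname{Tr}P_i\le\max_F\ell_i .$$

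*Proof.* Let $\pi$ be the affine map in Def. 2.1. After passing to a face of the psd cone, we may assume that the affine space contains a positive definite matrix. Semidefinite duality then gives $\ell_i(\pi(S))=a_i+\operatorname{Tr}(P_i'S)$ on that space, with $a_i\ge0$ and $P_i'$ psd. Choose a psd preimage $S_x$ of each $x\in F$, and put $P_i=P_i'\oplus a_i$ and $Q_x=S_x\oplus1$.

Compress all matrices to the sum of the ranges of the $Q_x$. Let $\bar Q$ maximize the determinant over the convex hull of the $Q_x$. Differentiating towards $Q_x$ gives $\operatorname{Tr}(\bar Q^{-1}Q_x)\le N+1$. Also $\operatorname{Tr}(P_i\bar Q)\le\max_F\ell_i$. Now replace $Q_x$ by $\bar Q^{-1/2}Q_x\bar Q^{-1/2}$ and $P_i$ by $\bar Q^{1/2}P_i\bar Q^{1/2}$. ∎

## 3. Codewords of Nearly Minimum Weight

A code may have very few words of weight close to $d$. The next lemma shows that shortening removes this obstacle. It shares with the threshold theorem of Tillich and Zémor [16] the principle that a large distance forces an abrupt transition.

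**Lemma 3.1.** *Let $C$ be a binary linear $[n,k,d]$ code with $k\ge1$. There are a set $I$ of coordinates and a positive integer $d'$ such that the subcode of words vanishing on $I$ has minimum distance at least $d'$ and contains at least*
$$\frac1{2n}\exp\Big(\frac{kd}{8n}\Big)$$
*nonzero words of weight less than $2d'$.*

*Proof.* Give the coordinates independent exponential lifetimes of mean 1. Let $C(t)$ be the subcode of words whose whole support is alive at time $t$. Put
$$d_j=2^jd,\qquad t_j=(1-2^{-j})\frac{k}{4n}.$$
Let $E_j$ be the event that $C(t_j)$ has no nonzero word of weight less than $d_j$. Then $\Pr(E_0)=1$.

Let $m\le n$ be the least index with $d_m>n$. On $E_m$ we have $C(t_m)=\{0\}$, which requires at least $k$ dead coordinates. The expected number of dead coordinates is at most $k/4$, so $\Pr(E_m)\le1/4$. Hence $\Pr(E_j\setminus E_{j+1})\ge1/(2n)$ for some $j<m$.

Condition on a state at time $t_j$ in which $E_j$ holds. Each nonzero word of $C(t_j)$ survives until $t_{j+1}$ with probability at most
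$$e^{-(t_{j+1}-t_j)d_j}=e^{-kd/(8n)}.$$
For $E_{j+1}$ to fail, one of its words of weight less than $2d_j$ must survive. By the union bound, some such state has the stated number of these words. Take $d'=d_j$ and let $I$ be the set of dead coordinates. ∎

**Example 3.2 (Family B).** In a graph of girth at least $d'$, a path of length less than $d'/2$ is determined by its ends. So there are only polynomially many cycles of length less than $2d'$. Shortening a cycle code deletes edges, and Lemma 3.1 therefore recovers the bound $kd/n=O(\log n)$ for cycle codes. Gurjar and Vishnoi [17] proved a polynomial count of this kind for regular matroids. In Sec. 5 we derive such a count from the mere existence of a small exact relaxation.

## 4. A Criterion for Harmful Pseudo-Codewords

We test a relaxation against a random family of valid inequalities. Inequalities of a similar form appear in Hrubeš [18] and in [8]. The test function is a truncated likelihood ratio, as in pseudo-calibration [19]. Comparing a psd factorization with squares of low degree is the method of [9], and smoothing the factors by noise is also used in [11]. The version we need is proved in full here.

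Throughout this section $T$ is a finite set, $0<q<1$, and $Y\subseteq T$ contains each element independently with probability $q$.

**Lemma 4.1.** *Let $P(Y)$ be a psd matrix of fixed order for every $Y\subseteq T$. There is a psd block matrix $(\Gamma_{A,B})_{A,B\subseteq T}$ such that*
$$\sum_{A,B\subseteq S}\Gamma_{A,B}=\mathbb E\,P(Y\cup S)\quad\text{for all }S\subseteq T,\tag{4.1}$$
$$\sum_{A,B\subseteq T}(q/2)^{|A|+|B|}\,\|\Gamma_{A,B}\|^2\le\mathbb E\,\|P(Y)\|^2.\tag{4.2}$$

*Proof.* Put $\rho=q/2$. We use induction on $|T|$, the empty set being trivial. Fix $i\in T$. Apply the induction hypothesis on $T\setminus\{i\}$ to the two functions $P(\,\cdot\,)$ and $P(\,\cdot\cup\{i\})$. Multiply block $(A,B)$ of each resulting matrix by $\rho^{(|A|+|B|)/2}$, and call the psd matrices so obtained $R_0$ and $R_1$. Then
$$(1-q)\|R_0\|^2+q\|R_1\|^2\le\mathbb E\|P(Y)\|^2 .$$
Let $a$ and $b$ be the psd square roots of $(1-q)R_0+qR_1$ and of $R_1$, and put $g=b-a$. The matrix
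$$R=\begin{pmatrix}a^2&\sqrt\rho\,ag\\ \sqrt\rho\,ga&\rho\,g^2\end{pmatrix}$$
is psd. Index its first half by the sets that omit $i$ and its second half by those that contain $i$. Put $\Gamma_{A,B}=\rho^{-(|A|+|B|)/2}R_{A,B}$. Then (4.1) holds for $i\notin S$ by the choice of $a$, and for $i\in S$ because $(a+g)^2=R_1$.

The left side of (4.2) equals $\|R\|^2$. Put $\Delta=b^2-a^2=bg+ga$. Since $\operatorname{Tr}(a\cdot gbg)\ge0$, we have
$$\|\Delta\|^2\ge\operatorname{Tr}\big((a^2+b^2)g^2\big).$$
The matrix $2(a^2+b^2)-g^2=(a+b)^2$ is psd, so $\operatorname{Tr}g^4\le2\|\Delta\|^2$. Therefore
$$\|R\|^2=\|a^2\|^2+2\rho\operatorname{Tr}(a^2g^2)+\rho^2\operatorname{Tr}g^4\le\|a^2\|^2+\frac{q}{1-q}\|\Delta\|^2,$$
where we used $2\rho+2\rho^2\le q/(1-q)$. As $\Delta=(1-q)(R_1-R_0)$, the last expression equals $(1-q)\|R_0\|^2+q\|R_1\|^2$. ∎

**Definition 4.2.** A *probe set* is a finite set $T$, each element of which sits on one of the $n$ coordinates. Several probes may sit on the same coordinate. We write $T(S)$ for the set of probes sitting on a set $S$ of coordinates.

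**Lemma 4.3.** *Let $C\subseteq\{0,1\}^n$ and $x_0\in C$. Let $T$ be a probe set with $T(x_0)=\emptyset$, let $\ell$ be an affine function with $\ell(x_0)=0$, and let $F\subseteq C$ be nonempty. Suppose that, for positive integers $D,w$ and positive numbers $M,\alpha,\beta$:*

*(a) $\ell\ge-M$ on $C$, and every $x\in F$ has $\ell(x)\le-1/M$ and $|T(x)|\le w$;*

*(b) every $D$-subset of $T$ lies in $T(x)$ for at most $\alpha|F|$ words $x\in F$;*

*(c) $\sum_{x\in C,\ \ell(x)<0}q^{|T(x)|}\le\beta$.*

*If a relaxation of size $N$ is exact at $x_0$, then*
$$1\le M^2w\,2^w\Big(q^{-D}\sqrt\beta+(N+1)(2/q)^{2D}\sqrt\alpha\Big).\tag{4.3}$$

*Proof.* Define the affine function
$$\ell_Y(x)=\ell(x)+M\,|T(x)\setminus Y|.$$
It vanishes at $x_0$, and $|\ell_Y|\le Mw$ on $F$. Call $Y$ *bad* if $T(x)\subseteq Y$ for some $x\in C$ with $\ell(x)<0$, and *good* otherwise. By (c), $\Pr(Y\text{ bad})\le\beta$.

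For good $Y$, the function $\ell_Y$ is nonnegative on $C$, and hence on the relaxation. Lemma 2.6 gives $\ell_Y(x)=\operatorname{Tr}(P(Y)Q_x)$ for $x\in F$, with $\|P(Y)\|\le Mw$ and $\|Q_x\|\le N+1$. Put $P(Y)=0$ for bad $Y$.

For $U\subseteq T$ let
$$\chi_U(Y)=\prod_{i\in U}\Big(\frac{\mathbf 1[i\in Y]}{q}-1\Big).$$
These functions are orthogonal, and $\mathbb E\chi_U^2\le q^{-|U|}$. Every function $\varphi$ of $Y$ satisfies
$$\sum_{U\subseteq S}\mathbb E[\varphi\chi_U]=\mathbb E\,\varphi(Y\cup S).\tag{4.4}$$
Our test function is
$$\kappa_x=\sum_{U\subseteq T(x),\ |U|\le2D}\chi_U .$$
For fixed $x$, the quantity $\ell_Y(x)$ has degree one in the indicators of $Y$. So (4.4) gives
$$\mathbb E[\ell_Y(x)\kappa_x]=\ell(x)\le-1/M\qquad(x\in F).\tag{4.5}$$

We bound the left side from below. Since $\mathbb E\kappa_x^2\le2^wq^{-2D}$, the bad sets contribute at least $-Mw\,2^{w/2}q^{-D}\sqrt\beta$.

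For the good sets, take $\Gamma$ from Lemma 4.1. Comparing (4.1) with (4.4) gives $\mathbb E[P\chi_U]=\sum_{A\cup B=U}\Gamma_{A,B}$. Hence their contribution is
$$\sum_{A,B\subseteq T(x),\ |A\cup B|\le2D}\operatorname{Tr}(Q_x\Gamma_{A,B}).$$
The terms with $|A|,|B|\le D$ have a nonnegative sum, because $\Gamma$ is psd. Each remaining pair has $|A\cup B|>D$ and $|A|+|B|\le4D$.

Let $\mu(U)$ be the fraction of $x\in F$ with $U\subseteq T(x)$. Then $\mu(A\cup B)\le\alpha$ for the remaining pairs, and $\sum_{A,B}\mu(A\cup B)\le4^w$. Average over $x\in F$ and use the Cauchy–Schwarz inequality with (4.2). The remaining pairs contribute at most
$$(N+1)\sum\mu(A\cup B)\|\Gamma_{A,B}\|\le(N+1)\,Mw\,(2/q)^{2D}\,2^w\sqrt\alpha$$
in absolute value. Together with (4.5) this proves (4.3). ∎

## 5. Hamming Balls with Many Codewords

The codes in this section need not be linear.

**Theorem 5.1.** *There is an absolute constant $c_1$ with the following property. Let $d$ be a positive integer, and let distinct words of $C\subseteq\{0,1\}^n$ have distance at least $d$. Suppose that some Hamming ball of radius $2d$ contains at least $e^h$ codewords. Then there is an $x_0\in C$ such that every relaxation of size $N$ that is exact at $x_0$ satisfies $h\le c_1\ln(2nN)$.*

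We know nothing about the codewords far from the ball, and there may be vastly more of them. A single linear inequality must both exclude them and select words that carry few probes. Lemma 5.2 finds the exchange rate between these two requirements. Lemma 5.3 places the probes, and Lemma 5.4 removes the part that the selected words have in common.

By a symmetry of the cube, we may center the ball at $0$. Fix
$$p=10^5,\qquad\Lambda=\big\lceil\exp(10^4\cdot3^p)\big\rceil,\qquad D=\Big\lfloor\frac{h}{10^3p\Lambda^2}\Big\rfloor,\qquad w=pD.$$
We may assume that
$$w\ge\Lambda\ln(2n),\tag{5.1}$$
since otherwise the theorem holds for a suitable $c_1$. Then $h\le2000\Lambda^2w$, so it suffices to prove $N\ge e^w$. We use (5.1) freely to absorb fixed powers of $n$, $\Lambda$ and $w$. Note also that $h\le n$.

**Lemma 5.2.** *There are a subcube $\Phi$, an integer $W$ with $d/2\le W<3d$, and a number $0<\lambda\le h$ with the following properties. Put*
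$$y(x)=\lambda(|x|-W),\qquad F=\{x\in C\cap\Phi:|x|=W\},\qquad\mathcal A=\{x\in C\cap\Phi:y(x)\le4\Lambda w\}.$$
*Then*

*(a) $e^{\Lambda w/2}\le|F|\le e^{\Lambda w}$;*

*(b) $\big||x|-W\big|\le d/\Lambda$ for all $x\in\mathcal A$;*

*(c) $\sum_{x\in\mathcal A}e^{-y(x)}\le e^w|F|$.*

*Proof.* Let $n_s$ be the number of codewords of weight $s$, and put $b=h/4$. Choose $W$ to maximize $n_s(3d-s)^b$ over $0\le s<3d$. Comparing with the most frequent weight $s\le2d$ gives
$$n_W\ge\frac{e^h3^{-b}}{n+1}\ge e^{h/2}>e^{\Lambda w}.$$
In particular, two codewords have weight $W$, so $W\ge d/2$. Put $z(x)=(W-|x|)/(3d-W)$. By maximality,
$$\sum_{x\in C,\ |x|<3d}(1+z(x))^b\le(n+1)\,n_W.\tag{5.2}$$

Split the cube along coordinates $1,2,\dots$ in turn. Stop at a subcube as soon as it contains at most $e^{\Lambda w}$ codewords of weight $W$. Call a final subcube *small* if it contains fewer than $e^{\Lambda w}/(2n)$ of them. At each split, at most one half is small, and it receives less than a fraction $1/(2n)$ of the words being split. There are at most $n$ levels, so at least $n_W/2$ words end in subcubes that are not small. By (5.2), one such subcube $\Phi$ satisfies
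$$\sum_{x\in C\cap\Phi,\ |x|<3d}(1+z(x))^b\le2(n+1)|F|\le e^{2\Lambda w}.\tag{5.3}$$
This subcube satisfies (a).

Put $z_0=4\Lambda w/b$, so that $z_0\le1/(50\Lambda)$ and $bz_0^2\le w/10$. By (5.3), every $x\in C\cap\Phi$ has $z(x)\le e^{2\Lambda w/b}-1\le z_0$. Take $\lambda=b/(3d-W)$. Then $y=-bz$, so $|z|\le z_0$ on $\mathcal A$, which gives (b). Finally, $\ln(1+z)\ge z-z^2$ for $|z|\le1/2$. Hence $e^{-y}\le(1+z)^be^{w/10}$ on $\mathcal A$, and (c) follows from (5.3). ∎

By (b) and the distance assumption,
$$|x\setminus X|\ge d/3\quad\text{and}\quad|X\setminus x|\ge d/3\qquad(X\in F,\ x\in\mathcal A,\ x\ne X).\tag{5.4}$$
Given a probe set $T$, we assign to a word the weight
$$\sigma(x)=e^{-y(x)}\Lambda^{\,w-|T(x)|}.$$
The next proof compares a planted experiment with an unplanted one, a device familiar from random constraint satisfaction [20].

**Lemma 5.3.** *There are probe sets $T,J$ and a family $G\subseteq F$ such that:*

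*(a) every $X\in G$ has $|T(X)|=w$ and $J(X)=\emptyset$;*

*(b) if $X\in G$, $x\in\mathcal A\setminus\{X\}$ and $J(x)=\emptyset$, then $e^{-y(x)}\Lambda^{-|T(x\setminus X)|}\le\Lambda^{-w/600}$;*

*(c) $\Lambda^{w/40}+\Theta\le e^{63w}|G|$, where $\Theta=\sum_{x\in\mathcal A,\ J(x)=\emptyset}2^{|T(x)|}\sigma(x)$.*

*Proof.* Let probes arrive on each coordinate according to independent Poisson processes of rate 1. Let $T_j$ consist of those that arrive by time $j/d$. Recall that $\mathbb E\,s^{|T_j(S)|}=\exp(-(1-s)j|S|/d)$. For $X\in F$ put
$$Z_j(X)=\sum_{x\in\mathcal A\setminus\{X\}}e^{-y(x)}\Lambda^{-|T_j(x\setminus X)|}.$$
This is nonincreasing in $j$ and depends only on the probes outside $X$. In the probabilities below, $X$ is uniform on $F$ and independent of the probes.

*Step 1: the time at which $Z_j$ falls below 1.* If $T_j(X)=\emptyset$ and $Z_j(X)<1$, then $X$ is the only word of $F$ that carries no probe. These events are therefore disjoint as $X$ ranges over $F$, and their two conditions are independent. So
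$$\Pr(Z_j(X)<1)\le e^{jW/d}/|F|.$$
For $j=\Lambda w/10$ this is at most $e^{-\Lambda w/5}$. For $j=8\Lambda w$, Lemma 5.2 and (5.4) give
$$\mathbb EZ_j(X)\le e^w|F|e^{-j/4}\le e^{-(\Lambda-1)w}.$$
Hence there is a $j$ with $\Lambda w/10\le j<8\Lambda w$ and
$$\Pr\big(Z_j(X)\ge1>Z_{j+1}(X)\big)\ge\frac1{16\Lambda w}.\tag{5.5}$$

Put $u=(w/100)\ln\Lambda$, $t=j/d$ and $t'=(1+u)/d$. Let $T=T_j$, and let $J$ consist of the probes that arrive in $(t,t+t']$. We record that
$$\Lambda w/20\le tW\le24\Lambda w,\qquad(t+t')d/\Lambda\le9w,\qquad t'W\le3+3u.\tag{5.6}$$

*Step 2: isolated words.* Let $Z^*(X)$ be the part of the sum $Z_j(X)$ that comes from words $x$ with $J(x\setminus X)=\emptyset$. By (5.4),
$$\mathbb E[Z^*(X)\mid X,T_{j+1}]\le e^{-u/3}Z_{j+1}(X).$$
By (5.5) and Markov's inequality, the event
$$Z_j(X)\ge1,\qquad Z^*(X)\le e^{-u/6}=\Lambda^{-w/600}\tag{5.7}$$
has probability at least $1/(16\Lambda w)-\Lambda^{-w/600}$. It depends only on $X$ and the probes outside $X$.

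Let $G$ consist of the $X\in F$ with $|T(X)|=w$, $J(X)=\emptyset$ and $Z^*(X)\le\Lambda^{-w/600}$. Then (a) and (b) hold for every outcome.

*Step 3: a lower bound on $|G|$.* Call $T$ *rich* if $\sum_{x\in\mathcal A}\sigma(x)\ge\Lambda^{w/18}/2$. Condition on $|T(X)|=w$ and $J(X)=\emptyset$. By (5.6), this event has probability
$$e^{-(t+t')W}\frac{(tW)^w}{w!}\ge e^{-(t+t')W}\Lambda^we^{-3w}.$$
The probes outside $X$ keep their law, and the $w$ probes on $X$ are independent and uniform on $X$. For $x\in\mathcal A\setminus\{X\}$ we have
$$\sigma(x)=e^{-y(x)}\Lambda^{-|T(x\setminus X)|}\cdot\Lambda^{|T(X\setminus x)|}.$$
By (5.4), each probe on $X$ lands in $X\setminus x$ with probability at least $1/9$. By Chernoff's bound, $|T(X\setminus x)|<w/18$ has probability at most $e^{-w/72}$. By Markov's inequality, with probability at least $1-2e^{-w/72}$ the words with $|T(X\setminus x)|\ge w/18$ account for at least half of $Z_j(X)$.

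If this happens together with (5.7), then $X\in G$ and $T$ is rich. The conditional probability is at least
$$\frac1{16\Lambda w}-\Lambda^{-w/600}-2e^{-w/72}\ge e^{-w}.$$
Writing $\Pi=|F|\Lambda^we^{-(t+t')W}$, we obtain
$$\mathbb E\big[|G|\,\mathbf 1_{\rm rich}\big]\ge\Pi e^{-4w}.\tag{5.8}$$

*Step 4: upper bounds.* We no longer condition on anything. By Lemma 5.2(b), (c) and (5.6),
$$\mathbb E\Theta=\Lambda^w\sum_{x\in\mathcal A}e^{-y(x)}e^{-(t'+t(1-2/\Lambda))|x|}\le\Pi e^{w+48w+9w}=\Pi e^{58w}.$$
In the same way, $\mathbb E\sum_{x\in\mathcal A}\sigma(x)\le\Pi e^{34w}e^{t'W}$. Since $1/18-3/100>1/40$, Markov's inequality and (5.6) give
$$\Pr(T\text{ rich})\le\Pi e^{35w}\Lambda^{-w/40}.$$
Hence $\mathbb E[(\Lambda^{w/40}+\Theta)\mathbf 1_{\rm rich}]<\Pi e^{59w}$. Comparing this with (5.8) shows that some outcome satisfies (c). ∎

Next we pass to words with a common core. This is a variant of the maximal-link argument from the theory of sunflowers and spread approximations [21, 22].

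**Lemma 5.4.** *There are a set $A\subseteq T$ and a family $F'\subseteq G$ of size $f\ge e^{100w}$ such that:*

*(a) $A\subseteq T(x)$ for all $x\in F'$;*

*(b) every $D$-subset of $T\setminus A$ lies in $T(x)$ for at most $f^{1/3}$ words $x\in F'$;*

*(c) $\Theta_A\le f^2/e$, where $\Theta_A$ is the sum of $\sigma(x)$ over all $x\in\mathcal A$ with $J(x)=\emptyset$ and $A\subseteq T(x)$.*

*Proof.* Lemma 5.3(c) and the choice of $\Lambda$ give $\ln(|G|/2)\ge100\cdot3^pw$.

We remove classes from $G$ as long as the remaining family $G'$ has at least $|G|/2$ words. Write $G'_A=\{x\in G':A\subseteq T(x)\}$. Among the sets $A$ with $|A|$ divisible by $D$ and $G'_A\neq\emptyset$, choose one that maximizes
$$3^{|A|/D}\ln|G'_A|,$$
and remove the class $G'_A$. Since $|A|\le w=pD$, comparison with the empty set gives $\ln|G'_A|\ge100w$. Comparison with the supersets of $A$ of size $|A|+D$ gives (b).

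The chosen sets $A$ are distinct, and each $T(x)$ has $2^{|T(x)|}$ subsets. So the numbers $\Theta_A$ sum to at most $\Theta\le e^{63w}|G|$. The removed classes contain at least $|G|/2$ words in total. Hence one of them, of size $f$, has $\Theta_A\le2e^{63w}f\le f^2/e$. ∎

*Proof of Th. 5.1.* Take any $x_0\in F'$, and put
$$q=f^{-1/(16D)},\qquad\tau=\tfrac12\ln\tfrac1q=\frac{\ln f}{32D},\qquad\theta=\max\{0,\ln\Lambda-\tau\},\qquad M=3n^2.$$
Let $\nu(x)$ be the number of fixed coordinates of $\Phi$ that $x$ violates, plus $|J(x)|+|A\setminus T(x)|$. Define
$$\ell(x)=y(x)+\theta\big(|T(x)|-w\big)-\frac{\operatorname{dist}(x,x_0)}{n}+M\nu(x).$$
Each term is the restriction of an affine function to the cube, and $\ell(x_0)=0$. We apply Lemma 4.3 to $\ell$, the probe set $T\setminus T(x_0)$ and the family $F'\setminus\{x_0\}$.

The first three terms of $\ell$ sum to at least $-\lambda W-w\ln\Lambda-1\ge-M$. On $F'\setminus\{x_0\}$ we have $\ell\le-1/n$. So hypothesis (a) holds. Since $A\subseteq T(x_0)$, Lemma 5.4(b) gives hypothesis (b) with $\alpha=f^{-1/2}$.

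For hypothesis (c), let $x\in C$ have $\ell(x)<0$, and put $v=|T(x)|-w$. Then $x\ne x_0$, $\nu(x)=0$, and
$$y(x)<1-\theta v\le1+w\ln\Lambda\le4\Lambda w.\tag{5.9}$$
So $x\in\mathcal A$, and $x$ occurs in the sum $\Theta_A$. By (5.9),
$$\ln\big(e\,\sigma(x)\big)\ge-v\min\{\ln\Lambda,\tau\},\quad\text{and hence}\quad e\,\sigma(x)\ge q^{\max\{v,0\}/2}.\tag{5.10}$$

We claim that $y(x)\le65D\ln\Lambda$. If $\theta=0$ or $v\ge0$, this is immediate from (5.9). Otherwise $\tau<\ln\Lambda$ and $v<0$, so (5.10) and Lemma 5.4(c) give $\tau|v|\le2\ln f$. Thus $|v|\le64D$, and the claim follows from (5.9).

Lemma 5.3(b), applied with $X=x_0$, now gives
$$|T(x\setminus x_0)|\ge w/600-65D\ge100D.$$
Also $|T(x\setminus x_0)|\ge v$. Combining these two bounds with (5.10),
$$q^{|T(x\setminus x_0)|}\le q^{50D}q^{\max\{v,0\}/2}\le q^{50D}\,e\,\sigma(x).$$
The sum over all such $x$ is at most $f^{-50/16}f^2\le1/f$. So hypothesis (c) holds with $\beta=1/f$.

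Inequality (4.3) becomes
$$1\le M^2w\,2^w\big(f^{-7/16}+(N+1)4^Df^{-1/8}\big)\le e^{3w}(N+2)f^{-1/8}.$$
As $f\ge e^{100w}$, we conclude that $N\ge e^w$. ∎

## 6. Relating the Codeword Cone and the Minimum Distance of a Linear Code

The running examples indicate what the answer should be.

**Example 6.1 (Families A and B).** Family A has exact relaxations of size at most $n\,2^{10kd/n}$, at rates from $1/2$ down to $0$ and at distances up to a linear one. Family B has exact relaxations of polynomial size, and it reaches $kd/n=\Theta(\log n)$. In both families, $kd/n$ can be of the same order as $\log(nN)$.

The main theorem says that no linear code does better.

**Theorem 6.2.** *There is an absolute constant $c$ such that, if a binary linear $[n,k,d]$ code with $k\ge1$ has an exact relaxation of size $N$, then*
$$\frac{kd}{n}\le c\,\ln(2nN).$$
*In particular, this holds if its codeword cone or its codeword polytope has size $N$.*

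*Proof.* Let $C'$, $I$ and $d'$ be the subcode, coordinate set and integer from Lemma 3.1. Apply Th. 5.1 to $C'$ with distance $d'$ and
$$h=\frac{kd}{8n}-\ln(2n).$$
Let $x_0\in C'$ be the resulting word. By Remark 2.3, the code $C$ has a relaxation $\mathcal K$ of size $N$ that is exact at $x_0$.

Intersect $\mathcal K$ with the subspace on which the coordinates in $I$ vanish. All vectors $x-x_0$ with $x\in C$ are nonnegative on $I$. So a nonnegative combination of them vanishes on $I$ only if it uses words of $C'$ alone. The intersection is therefore a relaxation of $C'$ of size $N$ that is exact at $x_0$. Th. 5.1 gives $h\le c_1\ln(2nN)$, and we may take $c=8(c_1+1)$. ∎

By Ex. 6.1, the theorem is tight up to the value of $c$. It applies directly to codes of sublinear distance. For instance, Reed–Muller codes of rate $1/2$ have $d=\sqrt{2n}$, so their exact relaxations have size $\exp(\Omega(\sqrt n))$.

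**Corollary 6.3.** *Consider binary linear codes of rate at least $r>0$ that have exact relaxations of size $N$.*

*(a) If $N$ is polynomial in $n$, then $d=O(\log n)$. Cycle codes attain this order.*

*(b) On the binary symmetric channel with crossover probability $\varepsilon<1/2$, the ML block error probability is at least $(2nN)^{-(c/r)\ln(1/\varepsilon)}$.*

*Proof.* Part (a) is Th. 6.2 together with Ex. 2.5. For (b), the ML decoder errs whenever the channel flips the whole support of a fixed word of weight $d$. This has probability $\varepsilon^d$, and $d\le(c/r)\ln(2nN)$. ∎

Without harmful pseudo-codewords, the error probability thus decays at best like a power of the decoder's size. By contrast, inexact relaxations of linear size correct a constant fraction of errors for expander codes [23]. On sufficiently good channels they give exponential decay.

**Remark 6.4.** The constant $c$ produced by the proof is far too large to matter at practical block lengths. The theorem asserts that harmful pseudo-codewords exist, but it does not estimate how often they cause a failure. It concerns convex relaxations and does not bound the running time of arbitrary ML decoders.

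We close with zeta functions. Let $\mathbf M(u)$ be a square matrix whose entries are polynomials in $u_1,\dots,u_n$ with nonnegative coefficients and no constant terms. Put
$$\zeta(u)=\det(I-\mathbf M(u))^{-1}.$$
The edge zeta function of [1] has this form. We call the cone spanned by the exponent vectors of the Taylor series of $\zeta$ its *Newton cone*.

**Corollary 6.5.** *Suppose that the Newton cone of $\zeta$ contains a binary linear $[n,k,d]$ code with $k\ge1$. If the entries of $\mathbf M(u)$ have fewer than $\exp(kd/(cn))/(2n)$ monomials in total, then some monomial of $\zeta$ has an exponent vector outside the codeword cone.*

*Proof.* Form a directed multigraph with one arc from $i$ to $j$ for each monomial in entry $(i,j)$, and label the arc by the exponent vector of that monomial. We have
$$\zeta=\exp\sum_{m\ge1}\frac{\operatorname{Tr}\mathbf M(u)^m}{m},$$
and no cancellation occurs. So the Newton cone is spanned by the label sums of closed walks. It is therefore a linear image of the cone of nonnegative circulations, whose size is the number of arcs. By Th. 6.2, this relaxation is not exact. Hence one of its generators lies outside the codeword cone. ∎
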